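\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OFF}{\mathrm{OFF}}
\newcommand{\ON}{\mathrm{ON}}
\newcommand{\LC}{\mathrm{LayerClock}}

\title{Finite-Time Instance Bounds and a Near-Optimal Policy\\ for Every Multihop Packet Network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a polylogarithmic factor, the least expected total queue length achievable in an arbitrary multihop packet network with fixed routes and Poisson arrivals. The answer is the value of an explicit convex program. It holds for each individual network, for every horizon at least as long as the routes, and for every load from $1/2$ up to and including the critical load. First, we show that the program bounds the cost of every schedule from below, even if the schedule knows all future arrivals. Second, we construct an online policy, $\LC$, that attains the bound. In a network with $n$ queues and over a horizon $T$, its cost is within a factor $O(\log^{10}(nT))$ of the clairvoyant optimum, with no extra link speed and no additive error. Third, at any load $\rho\in[1/2,1)$ we obtain a policy whose long-run mean delay is within a factor $O(\log^{10}(n/(1-\rho)))$ of optimal. No resource pooling condition or limiting regime is involved. By comparison, backpressure and the product-form bounds can exceed the optimum by a factor linear in the size of the network.
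\end{abstract}

\section{Introduction}

This paper concerns scheduling in multihop queueing networks. Packets arrive at random, each with a prescribed route, and every link forwards at most one packet per time slot. A controller decides which packet each link forwards. Its aim is to keep the total queue length, or equivalently the mean delay, small. This is the standard store-and-forward model of a communication network.

It has long been known how to keep such a network stable \citep{tassiulas}. Much less is known about how short the queues can be. The classical benchmark is the product-form expression $\sum_e\mu_e/(1-\mu_e)$, where $\mu_e$ is the load of link $e$ \citep{kelly}. However, the loads do not determine the optimum. Take $m$ links of load $\rho$. If each serves its own flow, the optimal backlog is of order $m/(1-\rho)$. If a single flow crosses all of them, it is of order $m+1/(1-\rho)$. In a general network the optimum depends on how the routes overlap, and on the time scale at which each overlap matters.

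\citet{liu} proposed to measure scheduling policies by nonasymptotic bounds that match up to explicit factors. They developed a finite-time minimax theory for single-hop systems, and asked whether optimal finite-time guarantees can be obtained in multihop networks. We pursue a stronger form of this goal, in which the guarantee must hold on each instance and not only on the worst member of a class. This leads to two questions.
\begin{itemize}
\item Given the routes, the arrival rates and a horizon, what is the least achievable expected queue length?
\item Can an online policy attain it?
\end{itemize}

\subsection{Contributions}

We answer both questions up to a polylogarithmic factor.
\begin{enumerate}[leftmargin=*]
\item \emph{A Formula for the Optimal Queue Length.} We associate with each instance a convex program of polynomial size. Its value $\Psi_T$ approximates both the online and the clairvoyant optimum (Theorem~\ref{thm:main}). To our knowledge, no approximation of this quality was known for general networks.

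\item \emph{A Lower Bound for All Schedules.} We test the workload process against prices that are linear in the arrival noise. Each choice of prices gives a lower bound that is valid even with knowledge of the future (Theorem~\ref{thm:lower}).

\item \emph{An Online Policy That Matches It.} $\LC$ gives each packet a timetable, and cancels the fluctuations of the link loads one time scale after another (Theorem~\ref{thm:upper}). The main difficulty is that packets are indivisible and take time to travel, so each correction creates new fluctuations further along the routes. We show that removing all of these costs only a polylogarithmic factor.

\item \emph{Near-Optimal Delay in Steady State.} Below the critical load, the same construction gives a stable policy whose mean delay is within a polylogarithmic factor of the best possible (Theorem~\ref{thm:steady}).
\end{enumerate}

\paragraph{Scope.} Our policy is centralized and is given the arrival rates. Arrivals are stationary, routes are fixed, and links do not interfere. Thus our model does not contain the time-varying scheduling sets of \citet{liu}, just as theirs does not contain multihop traffic. We have not tried to optimize the powers of the logarithm.

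\subsection{Related Works}

\paragraph{Backpressure and Heavy Traffic.} Backpressure is throughput optimal \citep{tassiulas}, but on a line its backlog can be quadratic in the number of links, while the optimum is linear \citep{bui}. Under complete resource pooling, MaxWeight and maximum pressure policies are asymptotically optimal \citep{stolyar,dailin}. These theorems fix the network and let the load tend to one. Our bounds are uniform in the network and the load, and allow any number of bottlenecks.

\paragraph{Queue-Size Scaling and Finite-Time Bounds.} \citet{jagabathula} obtain delay linear in the number of hops by emulating product-form queues. \citet{shah} use a related emulation in single-hop switched networks. Recent single-hop results include the peak-backlog laws of \citet{liang} and the nearly optimal scaling for input-queued switches under uniform traffic of \citet{ameen}. None of these compares a policy with the optimum of an arbitrary multihop instance.

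\paragraph{Bounds on the Optimum.} Linear programs give performance bounds for multiclass networks \citep{bertsimas,kumar}, without a general approximation ratio. Exact optimal control is provably intractable for closed networks with exponential service times \citep{papadimitriou}. With adversarial arrivals, no online policy has a constant competitive ratio for mean delay, even on a line \citep{antoniadis}.

\paragraph{Packet Routing.} A fixed set of packets can be delivered in time proportional to congestion plus dilation \citep{lmr,rothvoss}. Applying this to successive batches loses a constant factor of throughput, which rules out loads near one.

\paragraph{Sources of Our Techniques.} We take from \citet{lmr} and \citet{rothvoss} the idea of delaying pieces of routes on a hierarchy of lengths, with waiting time inserted between the pieces. The workload description is that of \citet{harrison}. Setting aside a random part of the arrivals for each level of a hierarchy also appears in \citet{ameen}. Our log-determinant program is modeled on optimal experimental design \citep{kiefer} and on Lewis weights \citep{cohen}.

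\subsection{Outline of Paper}

Section~\ref{sec:setup} introduces the model and states the main theorem. Section~\ref{sec:lower} gives the lower bound, and Section~\ref{sec:upper} gives the policy and its guarantee. Section~\ref{sec:steady} treats the steady state, and Section~\ref{sec:conclusion} lists open problems. Complete proofs are in Appendix~\ref{app}.

\section{Problem Setup and Main Result}\label{sec:setup}

\subsection{The Multihop Network Model}

\paragraph{Notation.} We write $\one_e$ for the $e$th unit vector, $|x|$ for the sum of the absolute values of the entries of $x$, and $x_+=\max\{x,0\}$. The letter $C$ denotes an absolute constant that may change from line to line.

\paragraph{Routes and Arrivals.} There is a finite set $E$ of links and a finite set $\mathcal R$ of routes. Route $r$ is a sequence $e(r,1),\dots,e(r,d_r)$ of distinct links, and every link lies on some route. We call $(r,k)$ a \emph{hop}. There is one queue per hop, hence $n=\sum_r d_r$ queues in all. Let $d=\max_r d_r$.

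At each time $t=1,2,\dots$, the number $A_r(t)$ of new packets on route $r$ is Poisson with mean $\lambda_r>0$. These numbers are independent. Put
\[
\mu_e=\sum_{r\ni e}\lambda_r,\qquad \rho=\max_e\mu_e,\qquad \Lambda=\sum_r\lambda_r,\qquad \bar\mu=\sum_e\mu_e=\sum_r\lambda_rd_r .
\]
We assume throughout that $1/2\le\rho\le1$. In particular $\bar\mu\ge1/2$ and $\Lambda\le\bar\mu\le n$.

\paragraph{Dynamics.} Let $Q_{r,k}(t)$ be the number of packets waiting for hop $(r,k)$ at time $t$. Let $D_{r,k}(t)\le Q_{r,k}(t)$ be the number that cross it in slot $t$, which is the interval $[t,t+1)$. Then $Q(0)=0$ and
\[
Q_{r,k}(t+1)=Q_{r,k}(t)-D_{r,k}(t)+D_{r,k-1}(t),\qquad D_{r,0}(t):=A_r(t+1).
\]
Each link carries at most one packet per slot.

\paragraph{Performance Metric.} A \emph{schedule} is any random sequence $D$ obeying these constraints. It may depend on future arrivals. A \emph{policy} is a schedule in which $D(t)$ depends only on the arrivals up to time $t$ and on independent randomness. The cost over a horizon $T\ge\max\{d,4\}$ is
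\[
J_T=\frac1T\sum_{t=1}^T\E|Q(t)| .
\]
Its infimum over schedules is $\OFF_T$, and its infimum over policies is $\ON_T$.

\subsection{The Convex Program}

\paragraph{Segments.} Regard a route as an interval of hops. Cut it into two intervals whose lengths differ by at most one, and repeat until single hops remain. All intervals produced, including the route itself, are called \emph{segments}. The segments of a route form a binary tree. There are at most $2n$ segments in all, and each hop lies in at most $H=\lceil\log_2d\rceil+1$ of them. For a segment $\beta$, let $\lambda_\beta$ be the rate of its route, and let $a_\beta\in\{0,1\}^E$ indicate its links.

\paragraph{Parameters.} Set
\[
S=\lfloor\log_2T\rfloor-1,\qquad \ell=C_0\lceil\log_2(2nT)\rceil,
\]
where $C_0$ is a sufficiently large absolute integer. Constants $C$ never depend on $C_0$. We may therefore use freely that $CS\le\ell$, $CH\le\ell$ and $(2nT)^C\le e^{\ell/10}$.

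\paragraph{The Program.} For a window length $L$ and $f\in\R^{\mathcal R}$, define
\[
\|f\|_L=\max\Big\{\Big(L\sum_r\lambda_rf_r^2\Big)^{1/2},\ \max_r|f_r|\Big\}.
\]
For a vector $\delta\in\R_+^E$ of spare capacities, define
\begin{equation}\label{eq:V}
V_L(\delta)=\sup_{\Theta}\Big\{L\sum_r\lambda_r\langle a_r,\theta_r\rangle
-16\ell L\sum_\beta\lambda_\beta\big(\|\Theta^{\top}a_\beta\|_L-1\big)_+
-16\ell L\sum_e\delta_e\|\Theta^{\top}\one_e\|_L\Big\}.
\end{equation}
Here $\Theta$ ranges over $E\times\mathcal R$ matrices, with columns $\theta_r$. This is a second-order cone program, and $V_L$ is convex in $\delta$. Taking $\Theta=0$ gives $V_L\ge0$, and $\langle a_r,\theta_r\rangle\le\|\Theta^\top a_r\|_L$ gives $V_L\le\Lambda L$.

Over a finite horizon, a controller can create spare capacity by never serving a fraction $p_r$ of the packets on route $r$. The spare capacity of link $e$ is then $\delta_e(p)=1-\sum_{r\ni e}\lambda_r(1-p_r)$. Our formula is
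\begin{equation}\label{eq:Psi}
\Psi_T=\bar\mu+\min_{p\in[1/(4T),\,1/2]^{\mathcal R}}\Big\{T\sum_r\lambda_rp_r+\max_{0\le s<S}V_{2^s}\big(\delta(p)\big)\Big\}.
\end{equation}
Every admissible $p$ has $\delta_e(p)\ge1/(4T)$.

\begin{theorem}[Instance Optimality]\label{thm:main}
For every network with $\rho\in[1/2,1]$ and every $T\ge\max\{d,4\}$,
\[
\ell^{-2}\,\Psi_T\ \le\ \OFF_T\ \le\ \ON_T\ \le\ \ell^{8}\,\Psi_T .
\]
In particular, $\ON_T=O(\log^{10}(nT))\,\OFF_T$.
\end{theorem}

This follows from Theorems~\ref{thm:lower} and~\ref{thm:upper} below. It also settles the minimax problem with known rates for every class of such networks with at most $n$ queues. Up to the same factors, the minimax cost is the supremum of $\Psi_T$ over the class.

\section{Instance Lower Bound}\label{sec:lower}

\subsection{The Bound and Its Interpretation}

\begin{theorem}[Lower Bound]\label{thm:lower}
Every schedule has $J_T\ge\ell^{-2}\Psi_T$.
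\end{theorem}

The term $\bar\mu$ in \eqref{eq:Psi} accounts for travel time, and $T\sum_r\lambda_rp_r$ for packets left unserved. The term $V_L$ is the backlog needed to absorb the noise of a window of length $L$. To read \eqref{eq:V}, think of $\theta_r$ as the change in link prices caused by one surplus arrival on route $r$. The first term is the expected price of the noise. A schedule can offset it by holding or releasing packets, or by idling. Holding a packet costs one unit, and a segment has only about $\lambda_\beta L$ packets available. This explains the second term. Link $e$ has only about $\delta_eL$ idle slots, which explains the third.

\subsection{Proof Sketch of Theorem~\ref{thm:lower}}

Let $W_e(t)$ count the packets in the network that have yet to cross $e$. Over a window, $W$ changes by the arrival noise, plus a drift, plus idleness. On the other hand, $W$ is a combination of the vectors $a_\beta$, with coefficients summing to at most $H|Q|$. We equate the two expressions and pair them with the random price vector $\Theta\xi$, where $\xi$ lists the centered arrival counts. Concentration gives deterministic bounds on the prices, so the dependence of the schedule on $\xi$ does not matter. Appendix~\ref{app:lower} has the details.

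\section{Finite-Time Performance Guarantees}\label{sec:upper}

\subsection{The $\LC$ Policy}\label{sec:policy}

The policy assigns each packet a \emph{due time} at each hop. A link can meet these times if they are almost evenly spaced on it. Poisson noise disturbs the spacing on every time scale. To cancel the noise on one scale, we slightly speed up or slow down the clocks followed by one class of packets on selected segments. This creates new noise, which is cancelled on the finer scales.

Fix a minimizer $p$ in \eqref{eq:Psi}. Put $\delta=\delta(p)$ and $U=\bar\mu+\max_{s<S}V_{2^s}(\delta)$. For $0\le s\le S$, let
\[
L_s=2^s,\qquad w_s=\ell^8L_s,\qquad \tau_s=\ell^{10}L_s .
\]
Note that $\tau_S\ge T+1$. A \emph{scale} is an index $0\le s<S$. Call a link \emph{heavy} if $\mu_e\ge1/2$, and \emph{light} otherwise. The set $E^*$ of heavy links has $|E^*|\le2\bar\mu$. The matrices below are indexed by $E^*$. A vector in $\R^E$ is restricted to $E^*$ whenever it is combined with such a matrix or with a vector in $\R^{E^*}$.

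\paragraph{Step 1: Weights.} The following lemma decides which segments and links absorb the noise on each scale. Its proof solves one concave program.

\begin{lemma}[Design]\label{lem:design}
For each scale $s$, with $L=L_s$, there are numbers $x_\beta,x_e\ge0$ and a norm $\sigma$ on $\R^{E^*}$ such that, with
\begin{equation}\label{eq:N}
N=I+32\ell L\sum_\beta\lambda_\beta x_\beta\,a_\beta a_\beta^\top+32\ell L\sum_{e\in E^*}\delta_ex_e\,\one_e\one_e^\top
\quad\text{and}\quad h(a)=a^\top N^{-1}a,
\end{equation}
the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\sigma(a)^2\ge h(a)+L\sum_{r:\,h(a_r)\le1}\lambda_r(a^\top N^{-1}a_r)^2$ for all $a$.
\item $x_e\sigma(\one_e)=1$ for $e\in E^*$. Also $x_\beta\sigma(a_\beta)\le1$, with equality if $h(a_\beta)>1$.
\item $\sum_{e\in E^*}\sigma(\one_e)^2+32\ell L\sum_\beta\lambda_\beta x_\beta\sigma(a_\beta)\le4U$.
\end{enumerate}
\end{lemma}

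We add a subscript $s$ to these objects when needed. A packet will be allowed
\[
b_e=\ell^7\Big(1+\sum_s\sigma_s(\one_e)\Big)
\]
time units to cross link $e$. For a light link the sum is zero.

\paragraph{Step 2: Blocks and Margins.} We now declare some segments \emph{split} at scale $s$. A segment is \emph{exposed} at scale $s$ if its parent is split at that scale. Define margins and durations by
\[
w_{s,\beta}=\begin{cases}w_s&\text{if $\beta$ is exposed at scale $s$},\\ w_s\,x_{s,\beta}\,\sigma_s(a_\beta)&\text{otherwise},\end{cases}
\qquad
\Delta_\beta=2{\sum_{k\in\beta}}'\,b_{e(r,k)}+2\sum_s\sum_{\alpha\subsetneq\beta}w_{s,\alpha}.
\]
Here $r$ is the route of $\beta$, the primed sum omits the last hop of $\beta$, and $\alpha$ ranges over segments. Start with nothing split, and apply the following rule for as long as it splits something new.
\begin{quote}
Suppose $\beta$ is a route or is exposed at scale $s$. If $\Delta_\beta>\tau_s$, or if $h_j(a_\beta)>1$ for some scale $j\ge s$, split $\beta$ at scale $s$.
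\end{quote}
A single hop has $\Delta_\beta=0$ and $h_j(a_\beta)\le1$, so it is never split. When the process stops, the \emph{blocks} at scale $s$ are the unsplit segments that are routes or are exposed.

\begin{lemma}[Blocks]\label{lem:blocks}
The blocks at scale $s$ partition each route, and they refine the blocks at every larger scale. Each has $\Delta_\beta\le\tau_s$ and $h_s(a_\beta)\le1$. Moreover, the deadlines
\[
K_r=2\sum_{e\in r}b_e+2\sum_s\sum_{\beta\subseteq r}w_{s,\beta}
\qquad\text{satisfy}\qquad\sum_r\lambda_rK_r\le20S\ell^7U .
\]
\end{lemma}

\paragraph{Step 3: Clocks.} A packet arriving on route $r$ at time $t$ is \emph{parked}, and never served, with probability $p_r$. Otherwise it receives a uniform \emph{label} $(c,j)$, where $c\in\{1,2\}$ is a \emph{team} and $j$ is a scale. It also receives a uniform timestamp $u_1\in[t,t+1)$. All these choices are independent. The timestamps for the different routes and labels then form independent Poisson processes on $[1,\infty)$, with rates
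\[
\tilde\lambda_r=\frac{\lambda_r(1-p_r)}{2S}\in\Big[\frac{\lambda_r}{4S},\frac{\lambda_r}{2S}\Big].
\]
The \emph{nominal times} $u=(u_k)$ of the packet are given by
\[
u_{k+1}=u_k+2b_{e(r,k)}+2\sum_s\ \sum_{\beta\text{ ends at }k}w_{s,\beta}.
\]
Thus $u_k=u_1+\pi_{r,k}$ for a constant $\pi_{r,k}$.

For each label $(c,j)$ and segment $\beta$, Step 4 will produce an \emph{offset} $o^c_{j,\beta}:[0,\infty)\to[0,2w_{j,\beta}]$. It is continuous, and linear between consecutive multiples of $\tau_j$. At hop $(r,k)$, packets with this label follow the \emph{clock}
\[
\chi_{r,k}^{c,j}(t)=t-\sum_{\beta\ni(r,k)}o^c_{j,\beta}(t).
\]
Its slopes differ from one by at most $2Hw_j/\tau_j=2H/\ell^2\le1/2$. The \emph{due time} $v_k$ of a packet is the unique time at which this clock shows $u_k$.

\begin{lemma}[Due Times]\label{lem:due}
For any offsets of this form, a packet on route $r$ with label $(c,j)$ satisfies:
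\begin{enumerate}[label=(\alph*)]
\item $0\le v_k-u_k\le\tau_j/2$;
\item $v_{k+1}-v_k\ge b_{e(r,k)}+\sum_{s\ne j}\sum_{\beta\text{ ends at }k}w_{s,\beta}$;
\item $v_k-v_i\le4\Delta_\beta$ whenever $i\le k$ are hops of a segment $\beta$;
\item $v_{d_r}+b_{e(r,d_r)}\le u_1+K_r$.
\end{enumerate}
The nominal times also satisfy (c), and they satisfy (b) with all scales included in the sum.
\end{lemma}

\paragraph{Step 4: Feedback.} We decompose the event that a hop has fallen due into contributions from the different scales. For $z\ge0$, let $i\tau_s$ be the first multiple of $\tau_s$ strictly above $z$, and define the ramp
\[
\psi_s(t,z)=\min\{1,(t/\tau_s-i)_+\}.
\]
It equals $0$ for $t\le z$ and $1$ for $t\ge z+2\tau_s$.

Fix a time $t\in[0,\tau_S]$, a packet, and a hop $k$ of its route. For a vector $z$ of times, which will be $u$ or $v$, put $\phi_s(z)=\psi_s(t,z_i)$, where $i$ is the first hop of the block at scale $s$ containing $k$. Also put $\phi_{-1}(z)=\one\{z_k<t\}$ and $\phi_S(z)=0$. Let $\eta_s=\phi_s-\phi_{s+1}$. If the packet has label $(c',j)$, define for each team $c$ and $-1\le s<S$
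\begin{equation}\label{eq:g}
g^c_s=\begin{cases}
\eta_s(u)&\text{if }c'\ne c,\\
\phi_s(v)-\phi_s(u)&\text{if }c'=c\text{ and }j=s+1,\\
\eta_s(v)-\eta_s(u)&\text{if }c'=c\text{ and }j>s+1,\\
0&\text{if }c'=c\text{ and }j\le s .
\end{cases}
\end{equation}
Summing over $s$ gives $\phi_{-1}(u)$ when $c\ne c'$, and $\phi_{-1}(v)-\phi_{-1}(u)$ when $c=c'$. Hence
\begin{equation}\label{eq:telescope}
\sum_c\sum_{s=-1}^{S-1}g^c_s=\one\{v_k<t\}.
\end{equation}

The \emph{signal} $Z^c_s(t)\in\R^E$ is the compensated sum of these terms. Precisely, $Z^c_{s,e}(t)$ is the sum of $g_s^c$ over all unparked packets at their hops on $e$, minus
\[
\sum_{(r,k):\,e(r,k)=e}\ \sum_{(c',j)}\tilde\lambda_r\int_1^\infty g^c_s\,du_1 .
\]
In the integral, due times are computed from the same clocks as for real packets. For $s\ge0$, the signal is linear between consecutive multiples of $\tau_s$.

Now fix a team $c$ and a scale $s$. Write $Z^c_s=Z'+Z''$, where $Z'$ comes from the routes that are unsplit at scale $s$, and $Z''$ from the others. Let $\iota_\beta=1$ if $\beta$ is an exposed block at scale $s$, and $\iota_\beta=0$ otherwise. With $N$ and $x$ from Lemma~\ref{lem:design}, put
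\[
\tilde N=N+32\ell L_s\sum_\beta\iota_\beta\lambda_\beta\,a_\beta a_\beta^\top,\qquad y'=N^{-1}Z',\qquad y''=\tilde N^{-1}Z'' ,
\]
and
\begin{equation}\label{eq:target}
\hat o_\beta=32\ell L_s\,\frac{\lambda_\beta}{\tilde\lambda_\beta}\Big(x_\beta\langle a_\beta,y'+y''\rangle+\iota_\beta\langle a_\beta,y''\rangle\Big).
\end{equation}
At each multiple of $\tau_s$ in $[0,\tau_S]$, let $o^c_{s,\beta}$ be the point of $[0,2w_{s,\beta}]$ nearest to $w_{s,\beta}+\hat o_\beta$. Interpolate linearly, and keep the offset constant after $\tau_S$.

By \eqref{eq:g}, the signal $Z_s^c$ involves only the nominal times of the other team, and the packets of team $c$ with scales above $s$. So the offsets are well defined by recursion from $s=S-1$ down to $s=0$. It also follows that \emph{the packets with a given label are independent of the clocks they follow}. This is the purpose of the two teams.

\paragraph{Step 5: Service.} At each integer time $t$, the packets with a due time on link $e$ in $[t-1,t)$ join a first-in first-out line at $e$. The link serves this line. If some packet has not reached $e$ when it should join, the policy stops serving altogether.

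\subsection{Performance of $\LC$}

\begin{theorem}[Upper Bound]\label{thm:upper}
$\LC$ is a policy, and for every $t\le T$ it satisfies
\[
\E|Q(t)|\le\ell^8\Psi_T,\qquad \E|Q(t)|^2\le C\ell^{16}\Psi_T^2 .
\]
For any integer $P\ge8/\min_e\delta_e$, the bounds remain true if all links are idle in the slots that are multiples of $P$.
\end{theorem}

\begin{proof}[Proof Sketch]
An offset $o_\beta$ lowers the expected number of due times on each link of $\beta$ by $\tilde\lambda_\beta o_\beta$. The choice \eqref{eq:target} makes these changes cancel the signal, up to two remainders. One is small enough to be buffered at the link. The other varies slowly enough to be absorbed by spare capacity. Independence and Lemma~\ref{lem:design} show that the required offsets fit within their margins. So every packet that is not parked meets its deadline, and Lemma~\ref{lem:blocks} bounds the backlog. Appendix~\ref{app:upper} has the details.
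\end{proof}

\section{Stability and Delay in the Interior of the Capacity Region}\label{sec:steady}

When $\rho<1$, restarting $\LC$ at polynomially spaced times gives a guarantee whose logarithmic factor does not grow with time.

\begin{theorem}[Steady State]\label{thm:steady}
Let $\varepsilon=1-\rho\in(0,1/2]$, $P=\lceil8/\varepsilon\rceil$ and $T=P\lceil C_1(n/\varepsilon)^5\rceil$, where $C_1$ is a sufficiently large absolute constant. Every schedule has $\liminf_{t\to\infty}J_t\ge\ell^{-2}\Psi_T$, and some policy has $\limsup_{t\to\infty}J_t\le2\ell^8\Psi_T$. The ratio of the two bounds is $O(\log^{10}(n/\varepsilon))$.
\end{theorem}

The proof is in Appendix~\ref{app:steady}. By Little's law, the optimal long-run mean delay is $\Psi_T/\Lambda$, up to the same factors.

\section{Conclusion and Future Directions}\label{sec:conclusion}

In a multihop packet network with stationary Poisson traffic, one convex program gives the optimal queue length up to a polylogarithmic factor. An online policy attains this value, so knowledge of future arrivals is worth at most such a factor.

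Several questions remain. We do not know the smallest possible ratio between $\ON_T$ and $\OFF_T$ as a function of $n$ and $T$, nor whether a distributed policy can match our guarantee. Learning the rates within the horizon would bring the result closer to the setting of \citet{liu}. Finally, it is natural to seek a similar formula with adaptive routing, with unreliable links, or with interference between links.

\appendix
\section{Technical Appendices}\label{app}

\subsection{A Concentration Inequality}

We use the following form of Bernstein's inequality.

\begin{lemma}\label{lem:bern}
Let $\Pi_1,\dots,\Pi_k$ be independent Poisson processes with intensity measures $\nu_1,\dots,\nu_k$. Let $f_i$ be a $\nu_i$-integrable function determined by $\Pi_1,\dots,\Pi_{i-1}$. Suppose that $|f_i|\le\mathsf M$ and $\int f_i^2\,d\nu_i\le\mathsf V_i$ for constants $\mathsf M$ and $\mathsf V_i$, and put $\mathsf V=\sum_i\mathsf V_i$. Then $X=\sum_i\int f_i\,d(\Pi_i-\nu_i)$ satisfies
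\[
\Pp\big(|X|>2\sqrt{\ell\,\mathsf V}+\ell\,\mathsf M\big)\le2e^{-\ell}.
\]
\end{lemma}

\begin{proof}
We have $e^z-1-z\le z^2$ for $|z|\le1$. Apply the exponential formula for Poisson processes to $\Pi_k,\dots,\Pi_1$ in turn, conditioning each time on the earlier processes. This gives $\E e^{zX}\le e^{z^2\mathsf V}$ for $|z|\le1/\mathsf M$. Now use Markov's inequality with $|z|=\min\{\sqrt{\ell/\mathsf V},1/\mathsf M\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Fix a schedule and write $J=J_T$. A packet on route $r$ stays for at least $d_r$ slots. Hence $\E|Q(t)|\ge\sum_r\lambda_r\min\{t,d_r\}$, and $T\ge d$ gives $J\ge\bar\mu/2$.

\paragraph{Choice of $p$.} Choose an integer $T'\in(T/2,T]$ with $\E|Q(T')|\le2J$, and set
\[
p_r=\max\Big\{\frac1{4T},\ \frac{\sum_k\E Q_{r,k}(T')}{2\lambda_rT'}\Big\}.
\]
At most $\lambda_rT'$ packets arrive on route $r$ by time $T'$ in expectation, so $p_r\le1/2$. Also $T\sum_r\lambda_rp_r\le\Lambda/4+2J\le3J$. Write $\delta=\delta(p)$. It suffices to prove that
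\begin{equation}\label{eq:goal}
V_L(\delta)\le24\ell HJ\qquad\text{for every integer }1\le L\le T/4,
\end{equation}
because $2^{S-1}\le T/4$, and then $\Psi_T\le(5+24\ell H)J\le\ell^2J$.

\paragraph{Workload.} Let $W_e(t)$ be the number of packets present at time $t$ that have yet to cross $e$. Consider a segment $\beta$ of route $r$ with first hop $k$. Let $k'$ be the first hop of its parent, with $k'=0$ if $\beta$ is the whole route. Define
\[
q_\beta(t)=\sum_{k'<i\le k}Q_{r,i}(t).
\]
The sum of $q_\beta$ over the segments containing a hop $(r,k)$ telescopes to $\sum_{i\le k}Q_{r,i}$. Hence $W=\sum_\beta q_\beta a_\beta$. At each depth of the tree the ranges $(k',k]$ are disjoint, so $\sum_\beta q_\beta\le H|Q|$. Finally, $q_\beta(t+1)-q_\beta(t)=D_{r,k'}(t)-D_{r,k}(t)$.

\paragraph{A Random Window.} Let $t$ be uniform on $\{0,\dots,T'-L\}$, independently of everything else. There are at least $T'/2$ possible values. So each slot belongs to the window $\{t,\dots,t+L-1\}$ with probability at most $2L/T'$. Let $I_e$ be the number of slots of the window in which $e$ is idle, and put
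\[
z_\beta=q_\beta(t+L)-q_\beta(t),\qquad \xi_r=\sum_{i=t+1}^{t+L}A_r(i)-\lambda_rL .
\]
The $\xi_r$ are independent centered Poisson variables. Counting arrivals and transmissions gives
\begin{equation}\label{eq:balance}
Y:=\sum_r\xi_ra_r=\sum_\beta z_\beta a_\beta+\sum_e\big(L(1-\mu_e)-I_e\big)\one_e .
\end{equation}
We claim that
\begin{equation}\label{eq:three}
\sum_\beta\E|z_\beta|\le8HJ,\qquad \E|z_\beta|\le4L\lambda_\beta,\qquad \E I_e\le4L\delta_e .
\end{equation}
The first bound holds because $\E|Q(t)|$ and $\E|Q(t+L)|$ are each at most $2TJ/T'\le4J$. The second holds because $\E\sum_{i<T'}D_{r,k}(i)\le\lambda_rT'$ for every $k\ge0$. For the third, the expected number of idle slots of $e$ among $0,\dots,T'-1$ is
\[
(1-\mu_e)T'+\E W_e(T')\le T'\Big(1-\mu_e+2\sum_{r\ni e}\lambda_rp_r\Big)\le2T'\delta_e .
\]

\paragraph{Testing Against Prices.} Fix $\Theta$ and let $\vartheta=\Theta\xi$. Then $\E\langle\vartheta,Y\rangle=L\sum_r\lambda_r\langle a_r,\theta_r\rangle$. Let $\mathcal G$ be the event that
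\[
|\langle a,\vartheta\rangle|\le3\ell\,\|\Theta^\top a\|_L\qquad\text{for all }a\in\{a_\beta\}_\beta\cup\{\one_e\}_e .
\]
By Lemma~\ref{lem:bern}, $\Pp(\mathcal G^c)\le6ne^{-\ell}\le(8T)^{-4}$. From \eqref{eq:balance} and \eqref{eq:three},
\[
\E\big[\langle\vartheta,Y\rangle\one_{\mathcal G}\big]\le3\ell\Big(8HJ+4L\sum_\beta\lambda_\beta\big(\|\Theta^\top a_\beta\|_L-1\big)_++5L\sum_e\delta_e\|\Theta^\top\one_e\|_L\Big).
\]
Each $Y_e$ is a centered Poisson variable with parameter at most $L$, so $\E Y_e^4\le4L^2$. Also $\E\vartheta_e^2\le\|\Theta^\top\one_e\|_L^2$. H\"older's inequality and $\delta_e\ge1/(4T)$ give
\[
\E\big[|\langle\vartheta,Y\rangle|\one_{\mathcal G^c}\big]\le\sum_e\|\Theta^\top\one_e\|_L\,\frac{\sqrt{2L}}{8T}\le L\sum_e\delta_e\|\Theta^\top\one_e\|_L .
\]
Adding the two estimates shows that the objective in \eqref{eq:V} is at most $24\ell HJ$. This proves \eqref{eq:goal}.\qed

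\subsection{Proofs of Lemmas~\ref{lem:design}--\ref{lem:due}}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
In this proof $e$ ranges over $E^*$. For a symmetric positive definite matrix $B$ and vectors $\theta_r\in\R^{E^*}$, put
\[
\sigma(a)^2=a^\top Ma,\qquad M=B^2+L\sum_r\lambda_r\theta_r\theta_r^\top .
\]
Maximize, over $B$ and $(\theta_r)$,
\begin{multline*}
\log\det B+L\sum_r\lambda_r\min\{\langle a_r,\theta_r\rangle,1\}-\frac12\sum_e\sigma(\one_e)^2\\
-32\ell L\sum_\beta\lambda_\beta\big(\sigma(a_\beta)-1\big)_+-32\ell L\sum_e\delta_e\sigma(\one_e).
\end{multline*}
For fixed $a$, the quantity $\sigma(a)$ is the Euclidean norm of a linear function of the variables. So the objective is concave. It tends to $-\infty$ at infinity, because of the third term, and as $B$ becomes singular. Hence a maximizer exists.

At a maximizer, zero belongs to the superdifferential. Thus there are supergradients $\kappa_r\in[0,1]$ of $\min\{\cdot,1\}$ at $\langle a_r,\theta_r\rangle$, and subgradients $\zeta_\beta\in[0,1]$ of $(\cdot-1)_+$ at $\sigma(a_\beta)$, with the following property. Put $x_e=1/\sigma(\one_e)$ and $x_\beta=\zeta_\beta/\sigma(a_\beta)$, with $x_\beta=0$ if $\zeta_\beta=0$. Define $N$ by \eqref{eq:N}. Then
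\[
N\theta_r=\kappa_ra_r,\qquad \tfrac12(BN+NB)=B^{-1}.
\]
Writing the second equation in an eigenbasis of $B$ gives $N=B^{-2}$. So $h(a)=a^\top B^2a$. The first equation gives $\langle a_r,\theta_r\rangle=\kappa_rh(a_r)$. Now $\kappa_r=1$ if this number is below one, and $\kappa_r=0$ if it is above one. Therefore $\kappa_r=\min\{1,1/h(a_r)\}$. This proves (a).

We have $\zeta_\beta=0$ if $\sigma(a_\beta)<1$, and $\zeta_\beta=1$ if $\sigma(a_\beta)>1$. Since $\sigma^2\ge h$, this proves (b). It also shows that $\zeta_\beta\sigma(a_\beta)$ is at least $\zeta_\beta$ and at least $(\sigma(a_\beta)-1)_+$.

For (c), note first that $\theta_r^\top N\theta_r=\kappa_r\langle a_r,\theta_r\rangle\le\langle a_r,\theta_r\rangle\le1$. By Cauchy--Schwarz, $|\langle a,\theta_r\rangle|\le\sqrt{h(a)}$. Let $\Theta$ have columns $\theta_r$, extended by zero on the light links. Then $\|\Theta^\top a\|_L\le\sigma(a)$ for every $a$. We compute $G=\operatorname{tr}(MN)$ in two ways. Expanding $N$ gives
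\[
G=\sum_e\sigma(\one_e)^2+32\ell L\sum_\beta\lambda_\beta\zeta_\beta\sigma(a_\beta)+32\ell L\sum_e\delta_e\sigma(\one_e).
\]
So $G$ bounds the left side of (c). Moreover, the two penalty terms in \eqref{eq:V}, evaluated at $\Theta$, total at most $G/2$. Expanding $M$ instead gives
\[
G=|E^*|+L\sum_r\lambda_r\theta_r^\top N\theta_r\le|E^*|+L\sum_r\lambda_r\langle a_r,\theta_r\rangle\le|E^*|+V_L(\delta)+G/2 .
\]
Hence $G\le2|E^*|+2V_L(\delta)\le4U$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
By Lemma~\ref{lem:design}(b), exposing a segment cannot decrease its margin. So durations only grow, and the reason for each split still holds when the process stops. The condition for splitting at scale $s+1$ implies the condition at scale $s$. By induction on the depth in the tree, a segment split at scale $s+1$ is split at scale $s$. The first two assertions follow.

Let $X=\sum_r\lambda_rK_r$. The durations of the segments at a fixed depth of route $r$ sum to at most $K_r$. Hence $\sum_\beta\lambda_\beta\Delta_\beta\le HX$, and the segments with $\Delta_\beta>\tau_s$ have total rate at most $HX/\tau_s$. By Lemma~\ref{lem:design}(b) and (c), the segments with $h_j(a_\beta)>1$ have total rate at most $U/(8\ell L_j)$. Sum this over $j\ge s$. The segments split at scale $s$ then have total rate at most $HX/\tau_s+U/(4\ell L_s)$, and the exposed segments have twice that rate at most. Using Lemma~\ref{lem:design}(c) for the remaining margins, we obtain
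\[
\sum_\beta\lambda_\beta w_{s,\beta}\le w_s\Big(\frac{2HX}{\tau_s}+\frac{U}{2\ell L_s}+\frac{U}{8\ell L_s}\Big)\le\frac{2HX}{\ell^2}+\ell^7U .
\]
Next, $\sum_{e\in E^*}\sigma_s(\one_e)\le\frac12(|E^*|+4U)\le3U$. Hence $\sum_e\mu_eb_e\le4S\ell^7U$. Altogether,
\[
X\le10S\ell^7U+4SHX/\ell^2 .
\]
Since $4SH\le\ell^2/2$, this gives $X\le20S\ell^7U$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:due}]
Write $\chi_k$ for the clock of the packet at hop $k$. Its slopes lie in $[1/2,3/2]$. Part (a) holds because the offsets at a hop total at most $2Hw_j\le\tau_j/2$.

For (b), the segments that contain $k$ but not $k+1$ are those that end at $k$. Therefore
\[
\chi_{k+1}(v_k)\le u_k+2\sum_{\beta\text{ ends at }k}w_{j,\beta}
=u_{k+1}-2\Big(b_{e(r,k)}+\sum_{s\ne j}\ \sum_{\beta\text{ ends at }k}w_{s,\beta}\Big).
\]
The slope of $\chi_{k+1}$ is at most $2$, so (b) follows.

For (c), a segment that ends at one of the hops $i,\dots,k-1$ is a proper subsegment of $\beta$. Hence $u_k-u_i\le\Delta_\beta$. A segment that contains $k$ but not $i$ is also a proper subsegment of $\beta$. Hence $\chi_k\ge\chi_i-\Delta_\beta$. Thus $\chi_k(v_i)\ge u_k-2\Delta_\beta$. The slope of $\chi_k$ is at least $1/2$, so (c) follows.

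For (d), all segments containing the last hop end there. So $v_{d_r}-u_{d_r}$ is at most twice the sum of their margins. By the definition of $K_r$, this is at most $u_1+K_r-u_{d_r}-2b_{e(r,d_r)}$.

The claims about nominal times follow from their definition and from $u_k-u_i\le\Delta_\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

\paragraph{Step 1: Causality.} We show by downward induction on $s$ that the offsets of scale $s$ on $[0,t]$ are known at time $t$. Let $t=(i+1)\tau_s$. The ramps $\psi_s(t,z)$ and $\psi_{s+1}(t,z)$ vanish if $z\ge i\tau_s$. Hence $Z^c_s(t)$, including its compensator, depends only on nominal and due times that precede $i\tau_s$. These are determined by the timestamps before $i\tau_s$ and by the clocks of larger scales on $[0,i\tau_s]$. So the offsets of scale $s$ on $[i\tau_s,(i+1)\tau_s]$ are known at time $i\tau_s$. Thus $\LC$ is a policy.

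\paragraph{Step 2: Each packet affects a signal only locally.} Fix a team $c$, a scale $s$ and $t\in[0,\tau_S]$. For a given packet, $g^c_s$ takes the same value at all hops of a block $\beta$ at scale $s$, because the blocks are nested. Call this value $g_\beta$, and note that $|g_\beta|\le2$. Write $u_\beta$ and $v_\beta$ for the times of the first hop of $\beta$. We claim that
\begin{equation}\label{eq:support}
g_\beta\ne0\quad\Longrightarrow\quad u_\beta\in\mathcal I\ \text{ or }\ v_\beta\in\mathcal I,\qquad\text{where }\mathcal I=[t-4\tau_s,\,t+8\tau_s].
\end{equation}
There are three kinds of terms to check.
\begin{itemize}
\item Consider $\eta_s(z)$, with $z\in\{u,v\}$ and $s<S-1$. Let $\beta'\supseteq\beta$ be the block at scale $s+1$. Lemmas~\ref{lem:blocks} and~\ref{lem:due}(c) give $z_\beta-8\tau_s\le z_{\beta'}\le z_\beta$. Both ramps in $\eta_s$ equal $0$ if $t\le z_\beta-8\tau_s$, and both equal $1$ if $t\ge z_\beta+4\tau_s$.
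\item For $s=S-1$, the only term is $\phi_s(u)$. It vanishes unless $0\le u_\beta<t\le2\tau_s$.
\item The term $\phi_s(v)-\phi_s(u)$ occurs for packets of scale $s+1$. For these, $0\le v_\beta-u_\beta\le\tau_s$ by Lemma~\ref{lem:due}(a). So the term vanishes unless $u_\beta<t<u_\beta+3\tau_s$.
\end{itemize}
This proves \eqref{eq:support}, which has two consequences.

First, fix $\beta$ and a label. Clock slopes are at most $3/2$. So the timestamps for which $g_\beta\ne0$ form a set of measure at most $12\tau_s+18\tau_s=30\tau_s$.

Second, consider a route that is split at scale $s$. All its blocks are exposed, so they have margin $w_s$. Due times enter $g^c_s$ only for packets of scale $j>s$. By Lemma~\ref{lem:due}(b), the values $u_\beta$ of consecutive blocks differ by at least $w_s$, and so do the relevant values $v_\beta$. Hence a packet has $g_\beta\ne0$ for at most $2(12\ell^2+1)\le26\ell^2$ blocks.

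\paragraph{Step 3: Concentration.} Fix a vector $z$. A packet contributes $f=\sum_\beta\langle z,a_\beta\rangle g_\beta$ to $\langle z,Z^c_s(t)\rangle$, where the sum is over the blocks of its route. Reveal first the packets of the other team, and then those of team $c$ in decreasing order of scale. For each group, the function $f$ is determined by the groups revealed before it. So Lemma~\ref{lem:bern} applies.

For an unsplit route, $f$ has one term. For a split route, Step 2 and Cauchy--Schwarz give $f^2\le26\ell^2\sum_\beta\langle z,a_\beta\rangle^2g_\beta^2$. Hence each of the following holds with probability at least $1-2e^{-\ell}$:
\begin{align}
|\langle z,Z'\rangle|&\le C\Big(\ell\tau_s\sum_{r\text{ unsplit}}\lambda_r\langle z,a_r\rangle^2\Big)^{1/2}+C\ell\max_{r\text{ unsplit}}|\langle z,a_r\rangle|,\label{eq:c1}\\
|\langle z,Z''\rangle|&\le C\Big(\ell^3\tau_s\sum_\beta\iota_\beta\lambda_\beta\langle z,a_\beta\rangle^2\Big)^{1/2}+C\ell^3\max_\beta\iota_\beta|\langle z,a_\beta\rangle| .\label{eq:c2}
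\end{align}

Fix $a\in\R^{E^*}$. Every block has $h(a_\beta)\le1$, and $\tilde N^{-1}\preceq N^{-1}$. So both for $z=N^{-1}a$ and for $z=\tilde N^{-1}a$, the maxima above are at most $\sqrt{h(a)}$. For $z=N^{-1}a$, the sum in \eqref{eq:c1} is at most $\sigma(a)^2/L_s$, by Lemma~\ref{lem:design}(a). For $z=\tilde N^{-1}a$, the sum in \eqref{eq:c2} is at most $z^\top\tilde Nz/(32\ell L_s)\le h(a)/(32\ell L_s)$. Since $\tau_s=\ell^{10}L_s$, we obtain
\begin{equation}\label{eq:y}
|\langle a,y'\rangle|\le C\ell^6\sigma(a),\qquad |\langle a,y''\rangle|\le C\ell^6\sqrt{h(a)}\le C\ell^6\sigma(a).
\end{equation}

We also need a crude bound on single coordinates. A packet has at most one hop on any link $e$. So Step 2 and Lemma~\ref{lem:bern} give, with probability at least $1-2e^{-\ell}$,
\begin{equation}\label{eq:crude}
|Z^c_{s,e}(t)|\le C\sqrt{\ell\tau_s}.
\end{equation}
This holds for $s=-1$ as well, with $\tau_{-1}:=\tau_0$. Indeed, by Lemma~\ref{lem:due}(a) and (c), $g^c_{-1}$ vanishes at hop $k$ unless $u_k$ or $v_k$ is within $4\tau_0$ of $t$.

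Let $\mathcal G$ be the event that the following hold for both teams.
\begin{itemize}
\item For every scale $s$ and every multiple of $\tau_s$ in $[0,\tau_S]$, \eqref{eq:y} holds for all $a\in\{a_\beta\}_\beta\cup\{\one_e\}_{e\in E^*}$, and \eqref{eq:crude} holds for all $e$.
\item For $s=-1$, \eqref{eq:crude} holds for all $e$ and all integers $0\le t\le T+1$.
\end{itemize}
There are at most $(2nT)^C$ conditions, so $\Pp(\mathcal G^c)\le e^{-\ell/2}$. In Steps 4 and 5 we work on $\mathcal G$.

\paragraph{Step 4: The due times are almost evenly spaced.} By \eqref{eq:target}, \eqref{eq:y} and $\lambda_\beta/\tilde\lambda_\beta\le4S$,
\[
|\hat o_\beta|\le CS\ell^7L_s\big(x_\beta\sigma(a_\beta)+\iota_\beta\big)\le w_{s,\beta}.
\]
So no offset is truncated, and $o^c_{s,\beta}=w_{s,\beta}+\hat o_\beta$ throughout $[0,\tau_S]$.

Let $F_e(t)$ be the number of due times on link $e$ that precede $t$. A packet has $v_k<t$ exactly when $u_1+\pi_{r,k}$ is below its clock at time $t$. Hence \eqref{eq:telescope} gives
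\[
F_e(t)=\sum_c\sum_{s=-1}^{S-1}Z^c_{s,e}(t)+\sum_{(r,k):\,e(r,k)=e}\ \sum_{(c,j)}\tilde\lambda_r\big(\chi^{c,j}_{r,k}(t)-\pi_{r,k}-1\big)_+ .
\]
Fix integers $0\le t'<t\le T+1$, and write $[f]=f(t)-f(t')$. Clocks are increasing, so removing the positive part can only increase the increment. The rates in the last double sum total $1-\delta_e$. Therefore
\begin{equation}\label{eq:incr}
[F_e]\le(1-\delta_e)(t-t')+\sum_c[Z^c_{-1,e}]+\sum_c\sum_{s=0}^{S-1}[R^c_{s,e}],
\end{equation}
where
\[
R^c_s=Z^c_s-\sum_\beta\tilde\lambda_\beta\,(o^c_{s,\beta}-w_{s,\beta})\,a_\beta .
\]
By \eqref{eq:crude}, the terms with $s=-1$ contribute at most $C\ell^{11/2}\le b_e/8$.

Suppose $e$ is heavy. Substituting \eqref{eq:target}, and using $Z'=Ny'$ and $Z''=\tilde Ny''$, we find
\[
R^c_{s,e}=(y'_e+y''_e)+32\ell L_s\delta_ex_e\,(y'_e+y''_e).
\]
Both terms are linear between multiples of $\tau_s$. The first is at most $C\ell^6\sigma_s(\one_e)$ in absolute value. Summed over $c$ and $s$, it contributes at most $b_e/8$ to \eqref{eq:incr}. The second is at most $C\ell^7L_s\delta_e$ in absolute value, since $x_e\sigma_s(\one_e)=1$. So its slopes are at most $C\ell^{-3}\delta_e$. Summed over $c$ and $s$, it contributes at most $\delta_e(t-t')/2$.

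Suppose $e$ is light, so that $\delta_e\ge1/2$. By \eqref{eq:crude}, the slopes of $Z^c_{s,e}$ are at most $C\sqrt{\ell/\tau_s}\le C\ell^{-4}$. The offset terms, summed over $c$ and $s$, have slopes at most $2H\mu_e/\ell^2$. So the last sum in \eqref{eq:incr} is at most $(CS\ell^{-4}+2H\ell^{-2})(t-t')\le\delta_e(t-t')/2$.

In both cases,
\begin{equation}\label{eq:bucket}
F_e(t)-F_e(t')\le(1-\delta_e/2)(t-t')+b_e/4 .
\end{equation}

\paragraph{Step 5: All deadlines are met.} Suppose the multiples of $P$ are idle slots; the argument also covers the case without idle slots. Among any $i$ consecutive slots, at least $(1-\delta_e/8)i-1$ are available. By \eqref{eq:bucket}, the line at $e$ holds at most $b_e/4+2$ packets at any time up to $T$. These are all served within $b_e-1$ slots. So a packet that joins with due time $v_k$ has crossed the link by time $v_k+b_e$. By Lemma~\ref{lem:due}(b), it reaches the next link by time $v_{k+1}$. It is also present for its first hop, since $v_1\ge u_1$.

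By induction on time, the policy does not stop before $T$. By Lemma~\ref{lem:due}(d), an unparked packet on route $r$ that is present at time $t\le T$ has $t<u_1+K_r$.

\paragraph{Step 6: Backlog.} On $\mathcal G$, every packet present at time $t\le T$ either is parked or arrived in the last $K_r+2$ slots, where $r$ is its route. The number of packets of these two kinds is a Poisson variable. By Lemma~\ref{lem:blocks}, its mean is at most
\[
T\sum_r\lambda_rp_r+20S\ell^7U+2\Lambda\le\tfrac12\ell^8\Psi_T .
\]
On $\mathcal G^c$, we bound $|Q(t)|$ by the total number of arrivals up to time $T$. This is Poisson with mean at most $nT$. By Cauchy--Schwarz, $\E[|Q(t)|^2\one_{\mathcal G^c}]\le C(nT)^2e^{-\ell/4}\le1$. Since $\Psi_T\ge1/2$, both bounds of the theorem follow.\qed

\subsection{Proof of Theorem~\ref{thm:steady}}\label{app:steady}

Divide time into \emph{epochs} $\{jT+1,\dots,(j+1)T\}$ for $j\ge0$.

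\paragraph{Lower Bound.} Restrict a schedule to the packets that arrive in one epoch. This gives a schedule for a copy of the problem with horizon $T$. So $\E|Q(t)|$ averages at least $\OFF_T$ over each epoch, and Theorem~\ref{thm:lower} applies.

\paragraph{A Crude Bound on $\Psi_T$.} Every admissible $p$ has $\delta_e(p)\ge\varepsilon$. By Cauchy--Schwarz,
\[
L\sum_r\lambda_r\langle a_r,\theta_r\rangle=\sum_e\sum_{r\ni e}L\lambda_r\Theta_{er}\le\sqrt L\sum_e\|\Theta^\top\one_e\|_L .
\]
So $V_L=0$ when $L\ge\varepsilon^{-2}$. For smaller $L$ we have $V_L\le\Lambda L\le n\varepsilon^{-2}$. Taking $p_r=1/(4T)$ gives $\Psi_T\le3n\varepsilon^{-2}$.

\paragraph{Upper Bound.} Serve the arrivals of each epoch with an independent copy of $\LC$ that leaves the multiples of $P$ idle. At the last time of epoch $j$, move its $B_j$ remaining packets to a first-in first-out recovery line. In each slot that is a multiple of $P$, advance the first packet of this line by one hop.

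The $B_j$ are independent and identically distributed. By Theorem~\ref{thm:upper}, $\E B_j^2\le C\ell^{16}n^2\varepsilon^{-4}$. Since $\ell=O(\log(C_1n/\varepsilon))$, a large enough $C_1$ ensures that
\[
T/P\ge2d^2\,\E B_j^2 .
\]
Let $Y_j$ be the number of hops outstanding in the recovery line just before batch $j$ joins. Then $Y_j$ is independent of $B_j$, and $Y_{j+1}\le(Y_j+dB_j-T/P)_+$.

We use the bound of \citet{kingman}: a random walk reflected at zero and started from zero, with step mean $-m<0$ and step variance $s^2$, has mean at most $s^2/(2m)$ at all times. Here $m\ge T/(2P)$ and $s^2\le d^2\E B_j^2$, so $\E Y_j\le1$.

A packet of batch $j$ spends at most $P(Y_j+dB_j)$ slots in the recovery line. So this line adds at most $(P/T)(\E B_j+d\,\E B_j^2)\le1$ to the time-averaged backlog. The packets outside the line contribute at most $\ell^8\Psi_T$, by Theorem~\ref{thm:upper}. Hence $\limsup_{t\to\infty}J_t\le\ell^8\Psi_T+1\le2\ell^8\Psi_T$.\qed

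\end{document}
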